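# Paley graphs of prime order have clique number below 0.683√p

Claude

*Autonomous unpublished manuscript*

**Abstract.** Hanson and Petridis proved that the Paley graph of prime order $p$ has clique number at most $\sqrt{p/2}+1\approx0.707\sqrt p$. We prove the bound $0.683\sqrt p$ for all large $p$, and show that it also holds for near-cliques. The proof uses a theta function with a capped spectrum. The cap comes from a new bound on rich Möbius transformations over $\mathbb F_p$.

## 1. Introduction

Let $p\equiv1\pmod4$ be prime and let $\chi$ be the Legendre symbol. The Paley graph $G_p$ has vertex set $\mathbb F_p$, with $a\sim b$ when $\chi(a-b)=1$.

**Previous results.** The classical bound on its clique number is $\omega(G_p)\le\sqrt p$, which is the value of the Lovász theta function [Lo]. Hanson and Petridis [HP] proved
$$\omega(G_p)\le\tfrac12\bigl(\sqrt{2p-1}+1\bigr).$$
Di Benedetto, Solymosi and White [DSW] gave another proof; see [CYY] for recent stability refinements. To my knowledge, the constant $1/\sqrt2=0.7071\ldots$ has not been improved.

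Magsino, Mixon and Parshall [MMP] found numerically that the theta bound for the neighbourhood of a vertex gives the same constant. Kunisky [Ku] asked whether convex relaxation can beat the Hanson–Petridis bound. He showed that it can, assuming an unproved conjecture on extreme eigenvalues.

**New results.** We beat the Hanson–Petridis constant unconditionally.

**Theorem 1.** There is $\eta>0$ such that, for every sufficiently large prime $p\equiv1\pmod4$ and every $A\subseteq\mathbb F_p$ with $|A|\ge0.683\sqrt p$,
$$\Bigl|\sum_{a,b\in A}\chi(a-b)\Bigr|\le(1-\eta)|A|^2.$$
In particular, $\omega(G_p)<0.683\sqrt p$ for all sufficiently large $p$.

The classical bound $\sqrt p\,|A|$ for this sum is trivial when $|A|\le\sqrt p$. We have not optimized the constant $0.683$, and the proof gives no explicit value for $\eta$ or for the threshold on $p$.

Theorem 1 fails in fields of square order, because of subfields. Primality enters only through the next result. Call $g\in\mathrm{PGL}_2(\mathbb F_p)$ *$k$-rich* if $g(a)\in A$ for at least $k$ elements $a\in A$.

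**Theorem 2.** Let $A\subseteq\mathbb F_p$ have size $N\le\sqrt p$. For $3\le k\le N$, the number of $k$-rich transformations is $O(N^6/k^5)$.

The analogue over $\mathbb C$ is due to Solymosi and Tardos [ST]. Lewko [Le] and Miao and Xie [MX] recently proved the Szemerédi–Trotter theorem over $\mathbb F_p$. Applying it after fixing one incidence, as in [Z], gives $O(N^6/k^4)$. That bound loses a logarithm in Lemma 3(b) below, which our argument cannot afford.

**Method.** Our relaxation resembles the generalized theta number studied by Sinjorgo and Sotirov [SS]. The latter is Lovász's program with a cap on the eigenvalues of the matrix variable. For circulant graphs, averaging over automorphisms turns it into a problem about Fourier coefficients.

We work with the circulant neighbourhood graph of [MMP], capping the eigenvalues in mean square. Theorem 2 shows that cliques obey the cap (§3). The cap lets us expand the spectrum in Mellin transforms of $\ell$-adic sheaves (§4). An analogue of the clique–coclique inequality then gives the constant $1/\sqrt2$ with a nonnegative remainder (§5). Finally, an explicit nonnegative function shows that the remainder is large (§6).

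## 2. Proof of Theorem 2

We use Stepanov's method with extra variables for derivatives. The extra variables and the coprimality step follow the approach of [Le]. The multiplicity argument in Case 1 is of the kind used for zero estimates in transcendence theory.

Three pairs $(a,g(a))$ determine $g$, so there are at most $N^6$ transformations to count. We may therefore assume $k\ge100$. Put
$$h=\lceil196N^2/k^2\rceil,\qquad D=\lfloor kh/6\rfloor .$$
Then $h\le197N^2/k^2$ and $D\ge kh/7$. Hence
$$h\le D,\qquad D^2\ge4N^2h,\qquad 3D\le kh/2<p.\tag{1}$$

**An auxiliary polynomial.** Let $\mathbb F=\overline{\mathbb F}_p$. Write $g=\left(\begin{smallmatrix}\alpha&\beta\\ \gamma&\delta\end{smallmatrix}\right)$, $u=\alpha x+\beta$ and $v=\gamma x+\delta$, so that
$$\mathbb F[x,\alpha,\beta,\gamma,\delta]=\mathbb F[x,u,v,\alpha,\gamma].$$
The *height* of a polynomial is its total degree in $\alpha,\gamma$ in the second set of variables. Height is additive on products.

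Let $\partial$ be differentiation in $x$ with $g$ fixed. Since $\partial u=\alpha$ and $\partial v=\gamma$, it raises the height by at most one and does not raise the degree in $u$.

For $(a,b)\in A^2$, put
$$\ell_{ab}(g)=\alpha a+\beta-b(\gamma a+\delta)=u-bv+(a-x)(\alpha-b\gamma).$$
These linear forms in $g$ have height one and are pairwise non-proportional.

Consider linear combinations $F$ of the monomials
$$x^iu^jv^{2D-j-s-t}\alpha^s\gamma^t\qquad(0\le i,j<D,\quad s,t\ge0,\quad s+t<h).$$
There are more than $D^2h^2/2$ such monomials. We require
$$\ell_{ab}\ \text{ divides }\ (\partial^lF)(a,g)\qquad\text{for all }(a,b)\in A^2,\ 0\le l<h.\tag{2}$$
Equivalently, $\partial^lF$ must vanish under the substitution $x=a$, $u=bv$. This substitution gives a homogeneous polynomial in $v,\alpha,\gamma$ of height at most $2h-2$, which has at most $2h^2$ coefficients. So (2) imposes at most $2N^2h^3$ linear conditions. By (1), it has a solution $F\ne0$. In the variables $(x,g)$ we have $\deg_xF<3D$.

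Write $F=F_0F_1$, where $F_0\in\mathbb F[g]$ collects the irreducible factors not involving $x$. Call $(a,b)$ *exceptional* if $\ell_{ab}\mid F_0$. By additivity of height, there are fewer than $h$ exceptional pairs. Thus at most $h^3$ transformations pass through $k/2$ or more exceptional pairs. Let $S$ be the set of all other $k$-rich transformations. We may assume $S\neq\emptyset$.

For a non-exceptional pair, (2) holds with $F_1$ in place of $F$. So for $g\in S$, the polynomial $F_1(x,g)\in\mathbb F[x]$ has at least $k/2$ roots of multiplicity at least $h$. By (1), it is zero.

Let $R=\sum_ix^iR_i(g)$ be the product of the distinct irreducible factors of $F_1$. Then $R(x,g)\equiv0$ for every $g\in S$. Every irreducible factor of $R$ has $x$-degree between $1$ and $p-1$, so $R$ and $\partial R$ are coprime. The forms $R_i$ have no common factor, so their common zero set $Z\subset\mathbb P^3_{\mathbb F}$ has dimension at most one.

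**Bézout's theorem.** Work over $\mathbb L=\mathbb F(x)$. The open set $\{v\ne0\}\subset\mathbb P^3_{\mathbb L}$ contains $S$. Embed it in $\mathbb P^1\times\mathbb P^2$ using the affine coordinates $(u/v;\ \alpha/v,\gamma/v)$. In these coordinates $\partial^lR$ has bidegree at most $(D,h-1+l)$.

Let $\Gamma$ range over the irreducible components of $\{R=\partial R=0,\ v\ne0\}$, and let $e_\Gamma$ be their multiplicities. These components are curves, and they cover $S$. Let $Y,E$ be the hyperplane classes of the two factors, and put $H=DY+hE$. Both $Y$ and $E$ have nonnegative degree on every curve, so
$$\sum_\Gamma e_\Gamma(\overline\Gamma\cdot H)\le H^3=3Dh^2,\qquad \sum_\Gamma e_\Gamma(\overline\Gamma\cdot Y)\le H^2Y=h^2.\tag{3}$$

*Case 1: some $\partial^lR$ does not vanish identically on $\Gamma$.* Take $l\ge2$ minimal. Let $\mathcal O$ be the localization of $\mathbb L[g]$ at the prime ideal of $\Gamma$, and put $I_j=(R,\partial R,\dots,\partial^jR)\mathcal O$.

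If $I_j=I_{j+1}$ for some $j<l$, then the proper ideal $I_j$ is stable under $\partial$. It would then contain the unit $\partial^lR$, which is impossible. So $I_1\subsetneq\dots\subsetneq I_l=\mathcal O$, and
$$e_\Gamma=\operatorname{length}(\mathcal O/I_1)\ge l-1\ge l/2.$$
Since $\partial^lR$ vanishes on $S$, we get $|S\cap\Gamma|\le l(\overline\Gamma\cdot H)\le2e_\Gamma(\overline\Gamma\cdot H)$. By (3), these curves contain at most $6Dh^2$ points of $S$ in total.

*Case 2: every $\partial^lR$ vanishes on $\Gamma$.* Since $\deg_xR<p$, Taylor's formula shows that every $R_i$ vanishes on $\Gamma$. Thus $\Gamma$ is an open subset of $C_{\mathbb L}$ for an irreducible curve $C\subseteq Z$ defined over $\mathbb F$.

Suppose $C$ meets $S$. Then $C$ contains only finitely many singular matrices, all defined over $\mathbb F$. The line $u=v=0$ consists of singular matrices and contains no point defined over $\mathbb F$. So $C_{\mathbb L}$ misses this line, which gives $\overline\Gamma\cdot Y=\deg C$.

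Because three pairs determine a transformation, $C$ lies in at most two of the planes $\ell_{ab}=0$. Intersecting $C$ with the other planes gives $(k-2)|S\cap C|\le N^2\deg C$. By (3), these curves contain at most $N^2h^2/(k-2)$ points of $S$ in total.

Altogether, the number of $k$-rich transformations is at most
$$h^3+6Dh^2+\frac{N^2h^2}{k-2}=O(N^6/k^5).\qquad\square$$

## 3. The spectrum of a near-clique

Put $\varepsilon=0.683$ and suppose that Theorem 1 is false. Then, along a sequence of primes $p\to\infty$, there are sets $A\subset\mathbb F_p$ with
$$N=|A|=\lceil\varepsilon\sqrt p\rceil,\qquad\sum_{a,b\in A}\chi(a-b)=(1-o(1))N^2.\tag{4}$$
To arrange this, multiply by a non-residue if necessary, and pass to a densest subset of size $N$. We shall derive a contradiction from (4).

Let $\nu$ be the probability distribution of the cross-ratio
$$\lambda=\frac{(c-a)(d-b)}{(c-b)(d-a)}$$
of a uniformly random ordered quadruple of distinct elements of $A$. For a character $\psi$ of $\mathbb F_p^\times$ and a function $t$ on $\mathbb F_p^\times$, put
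$$y(\psi)=1+(N-3)\sum_\lambda\nu(\lambda)\overline{\psi(\lambda)},\qquad \widehat t(\psi)=p^{-1/2}\sum_xt(x)\psi(x).$$
Write $\mathbb E$ for the average over $\psi$. Orthogonality of characters gives $\mathbb Ey=1$ and, for uniformly bounded $t$,
$$\mathbb E[y\,\widehat t\,]=\varepsilon\sum_\lambda\nu(\lambda)t(\lambda)+o(1).\tag{5}$$
Finally, let
$$t_E(\lambda)=p^{-1/2}\sum_z\chi\bigl(z(z-1)(z-\lambda)\bigr).$$

**Lemma 3.**

(a) The measure $\nu$ is invariant under the six Möbius maps permuting $0,1,\infty$. With $\nu$-probability $1-o(1)$, we have $\chi(\lambda)=\chi(1-\lambda)=1$.

(b) We have $0\le y\le N$ and $\mathbb Ey^2=O(1)$.

(c) We have $\sum_\lambda\nu(\lambda)t_E(\lambda)\ge\varepsilon-o(1)$.

*Proof.* (a) Permuting the quadruple gives the invariance. By (4), the quadruple is a clique with probability $1-o(1)$. In that case both $\lambda$ and $1-\lambda=\frac{(c-d)(b-a)}{(c-b)(d-a)}$ are squares.

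(b) The upper bound on $y$ is immediate. Nonnegativity follows from
$$y(\psi)=\frac1{N(N-1)(N-2)}\sum_{a\ne b}\Bigl|\sum_{c\in A\setminus\{a,b\}}\psi\Bigl(\frac{c-a}{c-b}\Bigr)\Bigr|^2.$$
Two quadruples have the same cross-ratio exactly when a Möbius transformation maps one to the other. By Theorem 2 and dyadic summation, the number of such pairs is
$$O\Bigl(\sum_{j\ge2}2^{4j}\cdot N^6/2^{5j}\Bigr)=O(N^6).$$
Hence $\mathbb Ey^2=1+(N-3)^2\sum_\lambda\nu(\lambda)^2=O(1)$.

(c) This is a version of Kelner's fourth-moment inequality for planted cliques; see [HKPRS]. Put $f(z)=\sum_{a\in A}\chi(z-a)$. We have the standard identity $\sum_zf(z)^2=N(p-N)$. By (4) and Hölder's inequality, $\sum_{z\in A}f(z)^4\ge(1-o(1))N^5$. Therefore
$$\sum_{\substack{a,b,c,d\in A\\ \text{distinct}}}\sum_z\chi\bigl((z-a)(z-b)(z-c)(z-d)\bigr)=\sum_z\bigl(f(z)^4+O(Nf(z)^2+N^2)\bigr)\ge(1-o(1))N^5.$$
For a clique quadruple, the substitution $w=\frac{(z-a)(d-b)}{(z-b)(d-a)}$ shows that the inner sum on the left is $\sqrt p\,t_E(\lambda)+O(1)$. For the remaining $o(N^4)$ quadruples, both the inner sum and $\sqrt p\,t_E(\lambda)$ are $O(\sqrt p)$ by the Hasse–Weil bound. Dividing by $N^4\sqrt p$ gives the claim. $\square$

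Part (b) is the spectral cap. From now on we use only (5) and Lemma 3.

## 4. Sheaves and their Mellin transforms

Fix an isomorphism $\overline{\mathbb Q}_2\cong\mathbb C$; weights refer to this isomorphism. Let $U=\mathbb P^1\setminus\{0,1,\infty\}$, with inclusion $j:U\to\mathbb G_m$.

We use the theory of Gabber–Loeser and Katz [Ka, Ch. 2–3]. Over $\overline{\mathbb F}_p$, the perverse sheaves on $\mathbb G_m$ with no Kummer subobject or quotient form a Tannakian category under middle convolution $*$. The unit is $\delta_1$. The dual $W^\vee$ is the Verdier dual pulled back by $x\mapsto1/x$. The dimension $d(W)$ is the Euler characteristic. The object $V*W$ is a quotient of the compactly supported convolution $V*_!W$, and the kernel has only Kummer constituents.

Call a local system on $U$ over $\overline{\mathbb F}_p$ *admissible* if it is tame and its local monodromies at $0,1,\infty$ have only the eigenvalues $\pm1$. Let $\mathcal C$ consist of the finite direct sums of $\delta_1$ and of objects $j_*\mathcal F[1]$, where $\mathcal F$ is admissible, irreducible and ramified at $1$.

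For $W\in\mathcal C$, write:

- $r$ for its generic rank;
- $r_\pm$ for the multiplicity of the eigenvalue $\pm1$ in its local monodromy at $1$;
- $n_\pm$ for the number of Jordan blocks there with that eigenvalue.

For $W=j_*\mathcal F[1]$, the Euler–Poincaré formula gives $d=r-n_+$. Define
$$\kappa(W)=d(W)-2r_-(W).$$
Since $0\le r_-\le d$, we have $|\kappa|\le d$. The next lemma is a form of the Thom–Sebastiani theorem.

**Lemma 4.** The class $\mathcal C$ is closed under duals and convolution, and $\kappa(V*W)=\kappa(V)\kappa(W)$. If $V,W$ are irreducible of positive rank, then $r(V*W)\le2r(V)r(W)$.

*Proof.* The statement about duals is clear. Tensor products of semisimple objects are semisimple in a Tannakian category of characteristic zero. By additivity, we may take $V=j_*\mathcal F[1]$ and $W=j_*\mathcal G[1]$ irreducible.

The definition of $\kappa$ extends additively to complexes. It vanishes on Kummer objects, and $\kappa(\delta_1)=1$. Also, $j_!\mathcal F[1]$ is an extension of $V$ by copies of $\delta_1$, and similarly for $\mathcal G$. It is therefore enough to study
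$$M=j_!\mathcal F[1]*_!j_!\mathcal G[1].$$
We must show that $M[-1]|_U$ is admissible of rank $2r(\mathcal F)r(\mathcal G)$, and that
$$\kappa(M)=\bigl(r_+(\mathcal F)-r_-(\mathcal F)\bigr)\bigl(r_+(\mathcal G)-r_-(\mathcal G)\bigr).\tag{6}$$

At $t\in U$, the stalk of $M[-1]$ is
$$H^1_c\bigl(\mathbb P^1\setminus\{0,1,t,\infty\},\ \mathcal F(x)\otimes\mathcal G(t/x)\bigr).$$
There is no $H^2_c$, because the two factors are irreducible and only the first is ramified at $1$. The rank is thus as claimed.

This family of curves is $M_{0,5}\to M_{0,4}$, with semistable compactification $\overline M_{0,5}\to\mathbb P^1$. The functions $x$ and $t/x$ are also forgetful maps to $M_{0,4}$. So the coefficient sheaf is tame along the boundary, with monodromy eigenvalues $\pm1$.

We apply the standard computation of nearby cycles for a tame sheaf on a semistable family [SGA7, Exp. I and XIII], which over $\mathbb C$ is A'Campo's formula. It shows that the compactly supported direct image is lisse on $U$ and tame at $0,1,\infty$. The class of its local monodromy in the Grothendieck group is a sum over the components $C$ of the singular fibre. Each component contributes the monodromy of the coefficient sheaf around $C$, multiplied by the Euler characteristic of $C$ minus its nodes and marked points.

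Here each singular fibre has two components, and both Euler characteristics are $-1$. Hence the eigenvalues on $H^1_c$ are exactly those of the coefficient sheaf around the two components. They are all $\pm1$.

At $t=1$, the coefficient sheaf is unramified along one component. The other is the exceptional curve over $(x,t)=(1,1)$. Around it, the monodromy is the tensor product of the monodromies of $\mathcal F$ and $\mathcal G$ at $1$. Thus
$$r_-(M)=r_+(\mathcal F)r_-(\mathcal G)+r_-(\mathcal F)r_+(\mathcal G).$$
The Künneth formula gives $d(M)=r(\mathcal F)r(\mathcal G)$, and (6) follows. $\square$

A *model* is a semisimple perverse sheaf on $\mathbb G_m$ over $\mathbb F_p$, pure of weight zero, whose base change lies in $\mathcal C$. Its Mellin transform is
$$e_W(\psi)=\sum_{x\in\mathbb F_p^\times}\psi(x)\operatorname{tr}(\mathrm{Frob}_x\mid W).$$
Let $\Psi_p$ be the set of characters other than $1$ and $\chi$. These characters are "good", in Katz's sense, for every model. We use three known facts.

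**(F1) Frobenius classes** [Ka, Ch. 4–6]. The Tannakian category generated by a model consists of models. Its arithmetic and geometric groups $G_{\rm arith}\supseteq G_{\rm geom}$ are reductive. Let $\mathcal K$ be a maximal compact subgroup of $G_{\rm arith}$. For each $\psi\in\Psi_p$ there is $\theta_\psi\in\mathcal K$ such that $e_W(\psi)=\operatorname{tr}(\theta_\psi\mid W)$ for every $W$ in the category. In particular, $e_{V*W}=e_Ve_W$ and $e_{W^\vee}=\overline{e_W}$ on $\Psi_p$.

**(F2) Monodromy at $0$ and $\infty$** [Ka, Thm. 16.1]. For a model $W$, form a multiset $\Lambda_\pm(W)$ of $d(W)$ integers as follows. Each Jordan block of size $s$ with eigenvalue $\pm1$ contributes $s$ if it is at $0$, and $-s$ if it is at $\infty$. All other entries are zero.

Up to sign, these are the Frobenius weights on Katz's fibre functor, applied to $W$ and to $W\otimes\mathcal L_{\chi(x)}$ respectively. Consequently, $\Lambda_\pm(V*W)$ is the multiset of pairwise sums of $\Lambda_\pm(V)$ and $\Lambda_\pm(W)$.

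**(F3) Deligne's bounds** [De]. Let $\mathcal F$ be a weight-zero local system on $U$ over $\mathbb F_p$ that is geometrically irreducible, admissible and ramified at $1$. Twisting $j_*\mathcal F[1]$ by $(-p^{-1/2})^{\deg}$ gives a model $W$, and every geometrically irreducible model of positive rank arises this way. We have $e_W=\widehat t$, where $t$ is the trace function of $j_*\mathcal F$. Moreover $|t|\le r(W)$, and $|e_W(\psi)|\le d(W)$ for every $\psi$.

For geometrically irreducible models of bounded rank,
$$\mathbb E|e_W|^2=1+O(p^{-1/2}),$$
and $\mathbb E\,e_V\overline{e_W}=O(p^{-1/2})$ unless $V$ and $W$ are geometrically isomorphic. In the latter case, $e_V$ and $e_W$ differ by a scalar of modulus one.

We also recall a consequence of Clifford theory. An irreducible model that is not geometrically irreducible is induced from a proper extension of $\mathbb F_p$, so its Mellin transform is zero.

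## 5. The main inequality

Fix a non-principal ultrafilter on our sequence of primes, and take all limits along it. Let $\mathcal B$ be the commutative $C^*$-algebra of uniformly bounded sequences of functions $f_p:\Psi_p\to\mathbb C$, modulo those with $\lim\|f_p\|_\infty=0$. Put
$$\langle f,f'\rangle=\lim\mathbb E\,f_p\overline{f'_p},\qquad\rho(f)=\lim\mathbb E\,yf_p.$$
Omitting the characters $1,\chi$ does not affect these limits, since $y\le N=o(p)$. By Lemma 3(b), $\rho$ is a positive functional with
$$\rho(1)=1,\qquad|\rho(f)|\le C\|f\|_2\tag{7}$$
for some constant $C$.

A *family* is a sequence $W=(W_p)$ of geometrically irreducible models of bounded rank. We identify families that are geometrically isomorphic for almost all $p$, in the sense of the ultrafilter, and fix a representative of each. The Jordan types of a family are constant for almost all $p$, so $r$, $r_\pm$, $n_\pm$, $d$ and $\kappa$ are defined for it.

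By (F3), the elements $e_W\in\mathcal B$ are orthonormal. Their span $\mathcal A$ is a unital algebra closed under conjugation. Indeed, by (F1) and Lemma 4, a product $e_Ve_W$ is the sum of the Mellin transforms of boundedly many irreducible models of bounded rank. Each of these is zero or a unimodular multiple of some basis element.

Put $\rho_W=\rho(e_W)$ and $m(W)=\kappa(W)/d(W)\in[-1,1]$. By (7), $\sum_W|\rho_W|^2<\infty$. This is where the spectral cap is needed.

**Proposition 5.** $\displaystyle\sum_Wm(W)|\rho_W|^2\ge0$.

*Proof.* Let $\mathcal H$ be the Hilbert space completion of $\mathcal A$. Put $z=\sum_W\overline{\rho_W}\,e_W\in\mathcal H$, so that $\rho(f)=\langle f,z\rangle$ for $f\in\mathcal A$. Let $T$ be the contraction of $\mathcal H$ given by $Te_W=m(W)e_W$. We must show that $\langle Tz,z\rangle\ge0$.

*Step 1: $z$ is a limit in $\mathcal H$ of squares of real elements of $\mathcal A$.* Since $\rho$ is real on real functions, there are real $f_n\in\mathcal A$ with $f_n\to z$. Write $f_n=f_n^+-f_n^-$. By the Weierstrass theorem, $f_n^+$ and $f_n^-$ are uniform limits of squares of real polynomials in $f_n$. In particular $\langle f_n^-,z\rangle\ge0$, so
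$$\|f_n^-\|_2^2=-\langle f_n^-,f_n\rangle\le\langle f_n^-,z-f_n\rangle.$$
Hence $\|f_n^-\|_2\le\|z-f_n\|_2\to0$, and $f_n^+\to z$.

*Step 2: $T(|q|^2)\ge0$ for every $q=\sum_ic_ie_{W_i}\in\mathcal A$.* Fix $p$, and consider the groups attached to the model $\bigoplus_iW_{i,p}$.

By Lemma 4, $\kappa$ is a ring homomorphism on the representation ring of $G=G_{\rm geom}$. The complexification of this ring is the ring $\mathbb C[G]^G$ of regular class functions. Since $G$ is reductive, the map $G\to\operatorname{Spec}\mathbb C[G]^G$ is surjective. So there is $\mu\in G$ with
$$\operatorname{tr}(\mu\mid V)=\kappa(V)$$
for every representation $V$. Replacing $\mu$ by its semisimple part, we may assume it is semisimple.

Applying $|\kappa|\le d$ to the symmetric powers of $V$ shows that the power series of $1/\det(1-s\mu\mid V)$ converges for $|s|<1$. The same holds for $V^\vee$. Hence all eigenvalues of $\mu$ have modulus one, and $\mu$ lies in a maximal compact subgroup $\mathcal K$ of $G_{\rm arith}$.

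For every irreducible representation $V$ of $G_{\rm arith}$, Schur's lemma gives
$$\int_{\mathcal K}\operatorname{tr}(\theta_\psi\,g\mu g^{-1}\mid V)\,dg=\frac{\kappa(V)}{d(V)}\,e_V(\psi).$$
Apply this to the constituents of each $W_i*W_{i'}^\vee$. Those that are not geometrically irreducible contribute zero. We find that $T(|q|^2)$ is represented by the functions
$$\psi\longmapsto\int_{\mathcal K}\Bigl|\sum_ic_i\operatorname{tr}(\theta_\psi\,g\mu g^{-1}\mid W_{i,p})\Bigr|^2dg,$$
which are nonnegative.

By Step 2, $\langle T(q^2),z\rangle=\rho(T(q^2))\ge0$ for real $q\in\mathcal A$. Step 1 and continuity finish the proof. $\square$

Let $M$ be an $r\times r$ matrix with eigenvalues $\pm1$, other than $\pm I$. With $r_\pm$ and $n_\pm$ defined from its Jordan form as before, put
$$\Delta(M)=\frac{r_-}{r-n_+}+\frac{r_+}{r-n_-}-1.$$
Then $\Delta(M)=\Delta(-M)\ge0$.

An irreducible tame local system on $U$ of rank at least two has no scalar local monodromy. Otherwise, a rank-one twist would factor through the abelian tame fundamental group of a twice-punctured line. For a family of rank at least two, we may therefore define $\Delta(W)$ as $\Delta$ of its monodromy at $1$.

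A group of order $24$ acts on these families. It is generated by pullback under the six Möbius maps permuting $0,1,\infty$, and by tensoring the local system with $\mathcal L_{\chi(x)}$ or $\mathcal L_{\chi(1-x)}$. It acts on the triple $(M_0,M_1,M_\infty)$ of local monodromies by permuting the entries and by changing the signs of two entries. By (5) and Lemma 3(a), **$|\rho_W|$ is constant on each orbit**.

**Corollary 6.** $\displaystyle\sum_{r(W)\ge2}\Delta(W)|\rho_W|^2\le1-2\varepsilon^2$.

*Proof.* In Proposition 5, the unit contributes $1$. There are exactly two families of rank one, given by $\mathcal L_{\chi(1-x)}$ and $\mathcal L_{\chi(x(1-x))}$. Each has $m=-1$ and, by (5), $|\rho_W|=\varepsilon$.

Pair each remaining family $W$ with its twist $W'$ by $\mathcal L_{\chi(1-x)}$. Then $|\rho_{W'}|=|\rho_W|$ and
$$m(W)+m(W')=2-\frac{2r_-}{r-n_+}-\frac{2r_+}{r-n_-}=-2\Delta(W).$$
Summing gives the claim. $\square$

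For an orbit $\mathcal O$ containing a family with local monodromies $(M_0,M_1,M_\infty)$, averaging over the group gives
$$\sum_{W\in\mathcal O}\Delta(W)=\frac{|\mathcal O|}3\bigl(\Delta(M_0)+\Delta(M_1)+\Delta(M_\infty)\bigr).\tag{8}$$
We call this number the *mass* of the orbit.

## 6. Proof of Theorem 1

Let $J_s$ be the unipotent Jordan block of size $s$. On $U$, the function $t_E$ is the trace function of the normalized Legendre local system. This system is geometrically irreducible, with local monodromies $(J_2,J_2,-J_2)$.

Let $K,L_1,L_2$ be the models given by (F3) for the following trace functions.

| Model | Trace function | $(M_0,M_1,M_\infty)$ | $d$ | $\kappa$ | $\Lambda_+$ | $\Lambda_-$ |
|---|---|---|---|---|---|---|
| $K$ | $\chi(1-x)$ | $(1,-1,-1)$ | $1$ | $-1$ | $\{1\}$ | $\{-1\}$ |
| $L_1$ | $\chi(1-x)t_E(x)$ | $(J_2,-J_2,J_2)$ | $2$ | $-2$ | $\{2,-2\}$ | $\{0,0\}$ |
| $L_2$ | $\chi(x(1-x))t_E(x)$ | $(-J_2,-J_2,-J_2)$ | $2$ | $-2$ | $\{0,0\}$ | $\{2,-2\}$ |

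By (5) and Lemma 3,
$$\rho(e_K)=\varepsilon,\qquad\rho(e_{L_1})=\rho(e_{L_2})\ge\varepsilon^2.$$

**A nonnegative function.** The substitution $z\mapsto z/x$ gives $t_E(1/x)=\chi(x)t_E(x)$. So the trace functions of $L_1$ and $L_2$ are real and invariant under $x\mapsto1/x$. Hence $e_{L_1}$ and $e_{L_2}$ take values in $[-2,2]$. Since $|e_K|\le1$,
$$(1-\operatorname{Re}e_K)(2-e_{L_1})(2-e_{L_2})\ge0.$$
Put
$$\xi_1=\max_{i=1,2}|\rho(e_{K*L_i})|,\qquad \xi_2=|\rho(e_{L_1*L_2})|,\qquad \xi_3=|\rho(e_{K*L_1*L_2})|.$$
Expanding the product and applying $\rho$ gives
$$4(\varepsilon+\varepsilon^2-1)\le4\xi_1+\xi_2+\xi_3.\tag{9}$$

**The four convolutions are geometrically irreducible.** By (F2), the monodromy of $L_1*L_1^\vee$ at $0$ has only the eigenvalue $1$. That of $L_2*L_2^\vee$ has only the eigenvalue $-1$. Their only common constituent is therefore $\delta_1$, which occurs once in each. So
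$$\operatorname{End}(L_1*L_2)\cong\operatorname{Hom}(L_1*L_1^\vee,\ L_2*L_2^\vee)$$
is one-dimensional, and the semisimple object $L_1*L_2$ is irreducible. Since $d(K)=1$, convolution with $K$ preserves irreducibility.

**Their local monodromies.** Fact (F2) determines $M_0$ and $M_\infty$, and hence $r$. Lemma 4 then gives $n_+=r-d$ and $r_-=(d-\kappa)/2$ at the point $1$. Put
$$P=\operatorname{diag}(1,-1,-1),\qquad Q=J_2^{\oplus2}\oplus(-J_2)^{\oplus2},\qquad B=J_3^{\oplus2}\oplus(-I_2).$$
The results are as follows, where $J$ is some unipotent $4\times4$ matrix.

| Model | $\Lambda_+$ | $\Lambda_-$ | $r$ | $(M_0,M_1,M_\infty)$ | Orbit size |
|---|---|---|---|---|---|
| $K*L_1$ | $\{3,-1\}$ | $\{-1,-1\}$ | $3$ | $(J_3,\ J_3,\ P)$ | $\ge12$ |
| $K*L_2$ | $\{1,1\}$ | $\{1,-3\}$ | $3$ | $(-P,\ J_3,\ -J_3)$ | $\ge12$ |
| $L_1*L_2$ | $\{2,2,-2,-2\}$ | $\{2,2,-2,-2\}$ | $8$ | $(Q,\ \text{unipotent},\ Q)$ | $\ge6$ |
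| $K*L_1*L_2$ | $\{3,3,-1,-1\}$ | $\{1,1,-3,-3\}$ | $8$ | $(B,\ I_4\oplus(-J),\ -B)$ | $\ge12$ |

To justify the last column, note that in each row one entry differs from the other two even up to sign. It can be moved to any of three positions. Sign changes then give four distinct triples of conjugacy classes in the first, second and fourth rows, and two in the third.

Direct calculation gives
$$\Delta(P)=1,\qquad\Delta(Q)=\Delta(B)=\tfrac13,\qquad\Delta\bigl(I_4\oplus(-J)\bigr)\ge\tfrac12.$$
By (8), the masses of the four orbits are at least $4$, $4$, $4/3$ and $14/3$. The first two orbits may coincide, so we use only one that attains $\xi_1$. The last two are distinct from it and from each other, by their Jordan types. Corollary 6 therefore gives
$$4\xi_1^2+\tfrac43\xi_2^2+\tfrac{14}3\xi_3^2\le1-2\varepsilon^2.\tag{10}$$

**The contradiction.** The left side of (9) is positive. By (9), (10) and the Cauchy–Schwarz inequality,
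$$16(\varepsilon+\varepsilon^2-1)^2\le\Bigl(4+\frac34+\frac3{14}\Bigr)(1-2\varepsilon^2)\le5(1-2\varepsilon^2).$$
For $\varepsilon=0.683$, the left side is $16(0.149489)^2>0.357$. The right side is $5(0.067022)<0.336$. So (4) is impossible, which proves the character sum bound in Theorem 1.

A clique $A$ has $\sum_{a,b\in A}\chi(a-b)=|A|^2-|A|$, so the bound on $\omega(G_p)$ follows. $\square$
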